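\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,latexsym}
\newcommand{\R}{{\mathbf R}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\tc}{{\rm\bf TC}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{{\rm op}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{proof}{\par\noindent{\bf Proof.} }{\par}

\title{Motion Planning in Projective Spaces and\\ the Hurwitz Problem on Sums of Squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Suppose that a line through the origin of $\R^n$ has to be turned from one given position to another. For $n\leq 8$, Farber, Tabachnikov and Yuzvinsky \cite{FTY} obtained explicit algorithms for this task from the complex numbers, the quaternions and the Cayley numbers. These multiplications satisfy $|xy|=|x||y|$. In any dimension $n$, a bilinear multiplication with this property and with values in $\R^N$ gives an algorithm with at most $N+1$ local rules. How large must $N$ be?

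This is the problem posed by Hurwitz \cite{Hu1} in 1898. It asks for the smallest number $N=\sigma(n)$ for which there is an identity
\begin{eqnarray}\label{hurwitz}
(x_1^2+\dots+x_n^2)(y_1^2+\dots+y_n^2)=\phi_1(x,y)^2+\dots+\phi_N(x,y)^2
\end{eqnarray}
with real bilinear forms $\phi_1,\dots,\phi_N$.

Since the work of Hopf and Stiefel, lower bounds for $\sigma(n)$ have come from the topology of projective spaces. One uses only that the forms $\phi_k$ have no common zero with $x\neq0$ and $y\neq 0$. By the main theorem of \cite{FTY}, the best bound of this kind that ignores bilinearity is
$$\sigma(n)\geq \tc(\RP^{n-1}),$$
where $\tc$ is the topological complexity of motion planning. The right-hand side is less than $2n$. To our knowledge no lower bound exceeding $2n$ has been proved for any $n$, and it has remained open whether $\sigma(n)=O(n)$.

We answer this question. The main result of the paper is that for all $n$
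$$\sigma(n)\geq \tfrac12\, n^{6/5}.$$
Thus the Hurwitz function grows superlinearly, and the topological obstruction misses it by a power of $n$. A bound of this order was previously known only for identities with integer coefficients \cite{HWY2}. The proof is elementary and uses no topology.

We also show that the phenomenon is stable. If (\ref{hurwitz}) is required to hold only up to a relative error $\varepsilon$, then $N/n$ must still tend to infinity as $\varepsilon\to0$ and $n\to\infty$.

\section{Motion planners and nonsingular maps}\label{planners}

This section recalls the results of \cite{FTY} that connect our problem with robotics. They are not needed in the proofs of the two main theorems.

The {\it topological complexity} $\tc(X)$ of a space $X$, introduced in \cite{F}, is the least number of open sets covering $X\times X$ over each of which a path from $A$ to $B$ can be chosen continuously in $(A,B)$. Such a choice is called a {\it local rule}.

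A continuous map $f:\R^r\times\R^s\to\R^N$ is {\it nonsingular} if $f(\lambda x,\mu y)=\lambda\mu f(x,y)$ for all real $\lambda,\mu$, and $f(x,y)\neq0$ whenever $x\ne0$ and $y\neq0$. It is proved in \cite{FTY} that {\it $\tc(\RP^{n-1})$ is the least $N$ for which a nonsingular map $\R^n\times\R^n\to\R^N$ exists.} Multiplication of polynomials of degree less than $n$ is such a map, with $N=2n-1$.

The coordinates $\phi_1,\dots,\phi_N$ of a nonsingular map give local rules as follows. Let $A\neq B$ be lines on which $\phi_k$ does not vanish. Choose unit vectors $x\in A$ and $y\in B$ with $\phi_k(x,y)>0$; they are determined up to a common sign. Then turn $x$ to $y$ along the shorter arc. One more rule takes care of the pairs of lines making an acute angle, including those with $A=B$.

If (\ref{hurwitz}) holds, the planner has an additional feature. The numbers $\phi_k(x,y)^2$, which depend only on $A$ and $B$, add up to $1$. So the multiplication supplies the local rules together with a probability distribution on them, given by biquadratic forms.

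\section{Normed maps}\label{normed}

We now fix the terminology and describe earlier work. A full account of the subject up to the year 2000 is given in Shapiro's book \cite{Sh}.

\begin{definition}{\rm
A bilinear map $f:\R^r\times\R^s\to\R^N$ is called {\it normed} if $|f(x,y)|=|x||y|$ for all $x\in\R^r$ and $y\in\R^s$.}
\end{definition}

For $r=s=n$ this is the identity (\ref{hurwitz}). Hurwitz \cite{Hu1} proved that $\sigma(n)=n$ only for $n=1,2,4,8$. The case $N=s$ was settled by Radon \cite{Ra} and Hurwitz \cite{Hu2}.

A normed map is nonsingular. This observation underlies the bounds of Hopf \cite{Ho} and Stiefel \cite{St}, and the $K$-theoretic bounds of Yuzvinsky \cite{Yu}. Together with the nonimmersion theorems of James \cite{Ja} and Davis \cite{Da}, it gives $\sigma(n)\geq 2n-O(\log n)$. Lam \cite{La} obtained further restrictions from other nonsingular maps hidden in a normed one; these restrictions are also linear in $n$.

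Hrube\v s, Wigderson and Yehudayoff \cite{HWY2} proved by a combinatorial argument that an identity (\ref{hurwitz}) with {\it integer} coefficients requires $\Omega(n^{6/5})$ squares. In that case the product of two basis vectors is a basis vector up to sign, and no such structure is present over $\R$. In the other direction, the best constructions we know are those of Hrube\v s \cite{Hr}, which use $O(n^{1.62})$ squares.

\section{The Gram matrix of a bilinear map}\label{gram}

Let $X=\R^r$, $Y=\R^s$ and $H=X\otimes Y$, and put $d=rs$. The letters $i,j$ index the standard basis of $X$, and $a,b$ index that of $Y$. The entries of a real matrix $M$ acting on $H$ are written $M(ia,jb)$. We denote by $\|M\|$ the Hilbert--Schmidt norm and by $\|M\|_\op$ the operator norm.

The {\it partial transpose} of $M$ is defined by
$$M^\Gamma(ia,jb)=M(ib,ja).$$
This operation is an involution which permutes the entries, so it preserves the Hilbert--Schmidt inner product. It fixes the identity matrix $I$ and takes symmetric matrices to symmetric matrices.

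\begin{lemma}\label{opnorm}
Let $M$ be symmetric and positive semidefinite. Suppose that $\langle x\otimes y,M(x\otimes y)\rangle\leq c$ for all unit vectors $x,y$. Then both $\|M\|_\op$ and $\|M^\Gamma\|_\op$ are at most $c\min(r,s)$.
\end{lemma}

\begin{proof}
By the singular value decomposition, a unit vector of $H$ has the form $h=\sum_k t_k\,x_k\otimes y_k$ with at most $\min(r,s)$ terms, where $x_k,y_k$ are unit vectors, $t_k\geq0$ and $\sum t_k^2=1$. We have
\begin{align*}
\langle h,Mh\rangle&=\sum_{k,l}t_kt_l\langle x_k\otimes y_k,M(x_l\otimes y_l)\rangle,\\
\langle h,M^\Gamma h\rangle&=\sum_{k,l}t_kt_l\langle x_k\otimes y_l,M(x_l\otimes y_k)\rangle .
\end{align*}
Each bracket on the right has absolute value at most $c$, by the Cauchy--Schwarz inequality for the form $M$. It remains to note that $(\sum t_k)^2\leq\min(r,s)$. \proofend
\end{proof}

Let $f:X\times Y\to\R^N$ be any bilinear map, and write $f_{ia}=f(e_i,e_a)$. Its {\it Gram matrix} is
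$$P(ia,jb)=\langle f_{ia},f_{jb}\rangle .$$
It is symmetric, positive semidefinite and of rank at most $N$. We shall also use the partial traces
$$P_X(i,j)=\sum_aP(ia,ja),\qquad P_Y(a,b)=\sum_iP(ia,ib),$$
and the four matrices
\begin{eqnarray}\label{four}
Q=P^\Gamma,\qquad U=P^{1/2},\qquad F=UQ,\qquad G=F^\Gamma .
\end{eqnarray}
Here $U$ is the positive semidefinite square root of $P$.

The next lemma is the standard Gram matrix form of the Hurwitz equations; compare \cite{CLR, HWY1}.

\begin{lemma}\label{basic}
If $f$ is normed, then
$$P+Q=2I,\qquad P_X\otimes P_Y=d\cdot I,\qquad \tr P=d,\qquad \|P\|_\op\leq\sqrt d .$$
\end{lemma}

\begin{proof}
Polarizing the identity $|f(x,y)|^2=|x|^2|y|^2$ in $x$ and in $y$ gives
$$\langle f_{ia},f_{jb}\rangle+\langle f_{ib},f_{ja}\rangle=2\delta_{ij}\delta_{ab},$$
which is the first assertion. Taking $a=b$ or $i=j$ and summing, we find $P_X=sI$ and $P_Y=rI$. This gives the next two assertions. The last one follows from Lemma \ref{opnorm}. \proofend
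\end{proof}

\section{The main results}\label{mres}

\begin{theorem}\label{main1}
If there exists a normed bilinear map $\R^r\times\R^s\to\R^N$, then
$$N\geq\tfrac12\,(rs)^{3/5}.$$
In particular, $\sigma(n)\geq\frac12 n^{6/5}$ for every $n$.
\end{theorem}

Comparing this with \S\ref{planners} we obtain:

\begin{corollary}
One has $\sigma(n)>2n$ for all $n>1024$, and
$$\sigma(n)>\tfrac14\,n^{1/5}\cdot\tc(\RP^{n-1})\quad\mbox{for all } n.$$
\end{corollary}

Nonsingular maps correspond to maps $S^{r-1}\times S^{s-1}\to S^{N-1}$ that are odd in each variable, and such maps exist with $N=r+s-1$. A metric condition changes the answer.

\begin{corollary}
If a map $g:S^{r-1}\times S^{s-1}\to S^{N-1}$ preserves distances in each variable separately, then $N\geq\frac12(rs)^{3/5}$.
\end{corollary}

\begin{proof}
A distance preserving map of unit spheres preserves inner products, so it is the restriction of a linear isometry. Hence the homogeneous extension of $g$ is bilinear and normed. \proofend
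\end{proof}

\begin{corollary}
Over an ordered field, $(x_1^2+\dots+x_r^2)(y_1^2+\dots+y_s^2)$ is not a sum of fewer than $\frac12(rs)^{3/5}$ squares of polynomials.
\end{corollary}

\begin{proof}
In a sum of squares over an ordered field, the parts of highest and of lowest degree in $x$ cannot cancel, and the same holds for $y$. So the polynomials being squared are bilinear. The identity persists over the real closure of the field. By Tarski's transfer principle there is then an identity of the same size over $\R$. \proofend
\end{proof}

Our second result concerns maps that are only approximately normed.

\begin{theorem}\label{main2}
Let $0\leq\varepsilon\leq\frac12$, and let $f:\R^n\times\R^n\to\R^N$ be a bilinear map such that
$$(1-\varepsilon)|x|^2|y|^2\leq|f(x,y)|^2\leq|x|^2|y|^2\quad\mbox{for all } x,y.$$
Then
$$N\geq\frac n{12}\,\bigl(\varepsilon+n^{-1/2}\bigr)^{-1/6}.$$
\end{theorem}

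Thus, for large $n$, every bilinear nonsingular map with $N\leq2n$ has distortion bounded away from zero. This applies to the maps of Milgram \cite{Mi}, which are proposed in \cite{FTY} as a source of explicit planners in high dimensions.

Both theorems come from applying three copies of $f$ to one special vector. Let $f$ be any bilinear map, and keep the notation (\ref{four}). Number the factors of $H^{\otimes4}$ by $0,1,2,3$. For a matrix $M$ on $H$, let $M_t$ denote the operator on $H^{\otimes 4}$ which acts by $M$ on the factor $t$. Operators acting on different factors commute.

Define $\psi\in H^{\otimes4}$ by its coordinates
\begin{eqnarray}\label{psi}
\psi(i_0a_0,\,i_1a_1,\,i_2a_2,\,i_3a_3)=U(i_1a_3,\,i_0a_2)\;U(i_2a_1,\,i_3a_0).
\end{eqnarray}
Note that for each $t$, one of the indices $i_t,a_t$ occurs in the first factor on the right and the other occurs in the second. Next define two vectors $z,w\in H\otimes(\R^N)^{\otimes3}$. Their components along the basis vector $i_0a_0$ of $H$ are
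\begin{align}
z(i_0a_0)&=\sum_{i_1,a_1,i_2,a_2,i_3,a_3}\psi(i_0a_0,i_1a_1,i_2a_2,i_3a_3)\; f_{i_1a_1}\otimes f_{i_2a_2}\otimes f_{i_3a_3},\label{z}\\
w(i_0a_0)&=\sum_{j,b}f_{jb}\otimes f_{i_0b}\otimes f_{ja_0}.\label{w}
\end{align}
The following three propositions hold for every bilinear map $f$.

\begin{prop}\label{norms}
For any matrix $M$ on $H$ and for $t=1,2,3$,
$$\langle\psi,M_t\psi\rangle=\tr\bigl(M(P_X\otimes P_Y)\bigr).$$
Moreover, $|z|^2=\langle\psi,P_1P_2P_3\psi\rangle$ and $|w|^2=\tr\bigl(P(P_X\otimes P_Y)\bigr)$.
\end{prop}

\begin{prop}\label{parity}
For any symmetric matrices $K,L,M$ on $H$,
$$\langle\psi,K_1L_2M_3\,\psi\rangle=\langle\psi,(K^\Gamma)_1(L^\Gamma)_2(M^\Gamma)_3\,\psi\rangle .$$
\end{prop}

\begin{prop}\label{pairing}
One has $\langle z,w\rangle=\tr(G^2Q)$.
\end{prop}

They are proved in \S\ref{proofs}. Here is how they are used. For a normed map the matrix $P-I$ changes sign under partial transposition. Since three is odd, Proposition \ref{parity} removes the leading term from $|z|^2$, so $z$ is short. On the other hand, if $N$ is small then $P$ has large eigenvalues, and Proposition \ref{pairing} shows that $z$ has a large component along $w$.

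Two ingredients are borrowed from quantum information theory. The invariance of product states under partial transposition is the basis of the criterion of Peres \cite{Pe}. The idea of testing a tensor power of a map on a vector entangled across the copies was used, with two copies, by Hayden and Winter \cite{HW}.

\medskip\noindent{\bf Proof of Theorem \ref{main1}.}
Let $f$ be normed, and put
$$\lambda=\frac{\tr P^2}{d}.$$
Since $P$ has trace $d$ and rank at most $N$, we have $d^2\leq N\tr P^2$, that is, $N\geq d/\lambda$. It therefore suffices to prove that $\lambda\leq2d^{2/5}$. Lemma \ref{basic} gives $\lambda\leq\sqrt d$.

{\it An upper bound for $|\tr(G^2Q)|$.} Let $C=P-I$. By Lemma \ref{basic} we have $C^\Gamma=-C$ and $\tr C^2=(\lambda-1)d$. Expand the product
$$P_1P_2P_3=(I+C_1)(I+C_2)(I+C_3).$$
By Proposition \ref{parity}, the terms with one or three factors $C$ contribute zero to $\langle\psi,P_1P_2P_3\psi\rangle$. Hence
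$$|z|^2=|\psi|^2+\sum_{1\leq t<t'\leq3}\langle C_t\psi,C_{t'}\psi\rangle .$$
Proposition \ref{norms} and Lemma \ref{basic} give
$$|\psi|^2=d^2,\qquad |C_t\psi|^2=d\tr C^2=(\lambda-1)d^2,\qquad |w|^2=d^2 .$$
So $|z|^2\leq d^2+3(\lambda-1)d^2\leq3\lambda d^2$, and Proposition \ref{pairing} yields
\begin{eqnarray}\label{upper}
|\tr(G^2Q)|\leq\sqrt{3\lambda}\;d^2 .
\end{eqnarray}

{\it A lower bound for $|\tr(G^2Q)|$.} The matrix $Q=2I-P$ commutes with $U$. Hence $F$ and $G$ are symmetric. Let $p$ run over the nonzero eigenvalues of $P$, with multiplicities, and put
$$S=\frac1d\tr(FQ)=\frac1d\sum_p\sqrt p\,(p-2)^2 .$$
Since $G=F^\Gamma$ and $P=Q^\Gamma$, we have $\tr(GP)=\tr(FQ)=Sd$. By the Cauchy--Schwarz inequality,
$$(Sd)^2=\bigl(\tr(GU\cdot U)\bigr)^2\leq\|GU\|^2\|U\|^2=d\,\tr(G^2P).$$
Also, because $p\leq\sqrt d$,
$$\tr G^2=\tr F^2=\sum_p p\,(p-2)^2\leq d^{1/4}\cdot Sd .$$
Therefore
\begin{eqnarray}\label{lower}
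-\tr(G^2Q)=\tr(G^2P)-2\tr G^2\geq d\,S\,(S-2d^{1/4}).
\end{eqnarray}

{\it Comparison.} By (\ref{upper}) and (\ref{lower}), $S(S-2d^{1/4})\leq\sqrt{3\lambda}\,d$, and so
$$S\leq(3\lambda)^{1/4}d^{1/2}+2d^{1/4}.$$
The function
$$h(p)=\frac{(p-2)^2}{\sqrt p}=p^{3/2}-4p^{1/2}+4p^{-1/2}$$
is convex for $p>0$. The weights $p/d$ add up to $1$, and $\sum_p(p/d)\,p=\lambda$. By Jensen's inequality, $S=\sum_p(p/d)\,h(p)\geq h(\lambda)$. Thus
\begin{eqnarray}\label{final}
\frac{(\lambda-2)^2}{\sqrt\lambda}\leq(3\lambda)^{1/4}d^{1/2}+2d^{1/4}.
\end{eqnarray}

Suppose that $\lambda>2d^{2/5}$. As $\lambda\leq\sqrt d$, this forces $d>2^{10}$ and hence $\lambda>32$. Substitute $d<(\lambda/2)^{5/2}$ into (\ref{final}) and divide by $\lambda^{3/2}$. We obtain
$$\Bigl(1-\frac2\lambda\Bigr)^2\leq3^{1/4}\,2^{-5/4}+2^{3/8}\lambda^{-7/8}.$$
The left-hand side exceeds $(15/16)^2>0.87$, while the right-hand side is less than $0.56+1/16$. This contradiction completes the proof. \proofend

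\section{Proofs of Propositions \ref{norms}, \ref{parity} and \ref{pairing}}\label{proofs}

\noindent{\bf Proof of Proposition \ref{norms}.}
Since $U$ is symmetric and $U^2=P$, we have
\begin{align*}
\sum_{a,j,b}U(ia,jb)\,U(i'a,jb)&=P_X(i,i'),\\
\sum_{i,j,b}U(ia,jb)\,U(ia',jb)&=P_Y(a,a').
\end{align*}
The same formulas hold with the two arguments of $U$ interchanged. In other words, if one of the four indices of $U$ is left free in a product of two copies of $U$, and the other three are summed, the result is $P_X$ or $P_Y$ according to the type of the free index.

Now
$$\langle\psi,M_t\psi\rangle=\sum M(i_ta_t,i_t'a_t')\,\rho(i_ta_t,i_t'a_t'),$$
where $\rho$ is obtained from a product of two copies of $\psi$ by summing over the six indices other than $i_t,a_t$. In (\ref{psi}) the indices $i_t$ and $a_t$ lie in different factors. The sum therefore splits into a product of two sums of the above kind, and $\rho=P_X\otimes P_Y$. This proves the first formula.

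The formula for $|z|^2$ is immediate from (\ref{z}) and the definition of $P$. Finally, (\ref{w}) gives
\begin{align*}
|w|^2&=\sum_{j,b,j',b'}P(jb,j'b')\sum_{i_0}P(i_0b,i_0b')\sum_{a_0}P(ja_0,j'a_0)\\
&=\sum_{j,b,j',b'}P(jb,j'b')\,P_Y(b,b')\,P_X(j,j'),
\end{align*}
as required. \proofend

\noindent{\bf Proof of Proposition \ref{parity}.}
Write (\ref{psi}) as $u(i_0,i_1,a_2,a_3)\,v(a_0,a_1,i_2,i_3)$. Then $\langle\psi,K_1L_2M_3\psi\rangle$ is the sum, over all indices, of
\begin{gather*}
u(i_0,i_1,a_2,a_3)\,u(i_0,i_1',a_2',a_3')\;v(a_0,a_1,i_2,i_3)\,v(a_0,a_1',i_2',i_3')\\
\times\;K(i_1a_1,i_1'a_1')\,L(i_2a_2,i_2'a_2')\,M(i_3a_3,i_3'a_3').
\end{gather*}
Interchange the names of the summation indices $(a_1,i_2,i_3)$ and $(a_1',i_2',i_3')$. The first line does not change. The entry of $K$ becomes
$$K(i_1a_1',i_1'a_1)=K^\Gamma(i_1a_1,i_1'a_1').$$
Since $L$ is symmetric, the entry of $L$ becomes
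$$L(i_2'a_2,i_2a_2')=L(i_2a_2',i_2'a_2)=L^\Gamma(i_2a_2,i_2'a_2').$$
The entry of $M$ changes in the same way as that of $L$. \proofend

\noindent{\bf Proof of Proposition \ref{pairing}.}
By (\ref{psi}), (\ref{z}) and (\ref{w}), the number $\langle z,w\rangle$ is the sum, over all ten indices, of
$$U(i_1a_3,i_0a_2)\,U(i_2a_1,i_3a_0)\;P(i_1a_1,jb)\,P(i_2a_2,i_0b)\,P(i_3a_3,ja_0).$$
Since $P$ is symmetric and $Q=P^\Gamma$, the last three factors equal
$$Q(ja_1,i_1b),\qquad Q(i_0a_2,i_2b),\qquad Q(i_3a_0,ja_3),$$
respectively. The indices $i_0,a_2$ and $i_3,a_0$ can now be summed out:
\begin{align*}
\sum_{i_0,a_2}U(i_1a_3,i_0a_2)\,Q(i_0a_2,i_2b)&=F(i_1a_3,i_2b)=G(i_1b,i_2a_3),\\
\sum_{i_3,a_0}U(i_2a_1,i_3a_0)\,Q(i_3a_0,ja_3)&=F(i_2a_1,ja_3)=G(i_2a_3,ja_1).
\end{align*}
What remains is
$$\langle z,w\rangle=\sum G(i_1b,i_2a_3)\,G(i_2a_3,ja_1)\,Q(ja_1,i_1b)=\tr(G^2Q).$$
\proofend

\section{Approximately normed maps}

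For the maps of Theorem \ref{main2} the equation $P+Q=2I$ fails. However, $P+Q$ is still small in the Hilbert--Schmidt norm, and this is enough for the argument of \S\ref{mres}.

\medskip\noindent{\bf Proof of Theorem \ref{main2}.}
Put $\eta=\varepsilon+n^{-1/2}$. Since $f(x,\cdot)$ is injective for $x\neq0$, we have $N\geq n$, so we may assume that $\eta<1$.

The hypothesis gives $P_X\leq nI$, $P_Y\leq nI$ and $n^2/2\leq\tr P\leq n^2$. By Lemma \ref{opnorm},
\begin{eqnarray}\label{crude}
\|P\|_\op\leq n,\qquad\|Q\|_\op\leq n,\qquad\|Q\|=\|P\|\leq n^{3/2}.
\end{eqnarray}
Let $E=P+Q$. We claim that
\begin{eqnarray}\label{error}
\|E\|\leq3\eta\,n^{3/2}.
\end{eqnarray}
Indeed, the entries $D(ia,jb)$ of $D=I-E/2$ are symmetric in $i,j$ and symmetric in $a,b$. For $x\in\R^n$ consider the symmetric matrix
$$D_x(a,b)=\sum_{i,j}x_ix_jD(ia,jb).$$
Its quadratic form is $y\mapsto|x|^2|y|^2-|f(x,y)|^2$, so $\|D_x\|^2\leq n\varepsilon^2|x|^4$. Average this inequality over a standard Gaussian vector $x$. For a symmetric matrix $M$, the mean of $\langle x,Mx\rangle^2$ is $2\|M\|^2+(\tr M)^2$. Hence the mean of $\|D_x\|^2$ is at least $2\|D\|^2$, and the mean of $|x|^4$ is $n(n+2)\leq3n^2$. We get $2\|D\|^2\leq3\varepsilon^2n^3$. Thus $\|E\|\leq2n+\sqrt6\,\varepsilon n^{3/2}$, which proves (\ref{error}).

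{\it The upper bound.} By Proposition \ref{norms} we have $|w|\leq n^2$, and $|M_t\psi|\leq n\|M\|$ for every symmetric $M$ and $t=1,2,3$. By Propositions \ref{norms} and \ref{parity},
\begin{align*}
2|z|^2&=\langle\psi,(P_1P_2P_3+Q_1Q_2Q_3)\psi\rangle\\
&=\langle\psi,(E_1P_2P_3-Q_1E_2P_3+Q_1Q_2E_3)\psi\rangle .
\end{align*}
In each of the three terms, move $E$ to the left side of the inner product and bound one of the other two factors by its operator norm. By (\ref{crude}) and (\ref{error}), each term has absolute value at most $n\|E\|\cdot n\|P\|\cdot n\leq3\eta n^6$. So $|z|\leq3\sqrt\eta\,n^3$, and Proposition \ref{pairing} gives
\begin{eqnarray}\label{upper2}
|\tr(G^2Q)|\leq3\sqrt\eta\;n^5 .
\end{eqnarray}

{\it The lower bound.} Put $F'=-P^{3/2}$ and $G'=(F')^\Gamma$. Both matrices are symmetric, and $F=F'+UE$. Since $\|U\|_\op\leq\sqrt n$, we have
$$\|G\|\leq n^2,\qquad\|G'\|=\|F'\|\leq n^2,\qquad\|G-G'\|\leq3\eta n^2 .$$
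As $P^{3/2}\leq\sqrt n\,P$, Lemma \ref{opnorm} also gives $\|G'\|_\op\leq n^{3/2}$. Consequently
\begin{align*}
|\tr(G^2Q)-\tr(G'^2Q)|&\leq\|G-G'\|\,\bigl(\|G\|+\|G'\|\bigr)\,\|Q\|_\op\leq6\eta n^5,\\
|\tr(G'^2E)|&\leq\|G'\|_\op\,\|G'\|\,\|E\|\leq3\eta n^5 .
\end{align*}
Since $P=E-Q$, these estimates and (\ref{upper2}) imply $\tr(G'^2P)\leq12\sqrt\eta\,n^5$. By the Cauchy--Schwarz inequality,
$$\bigl(\tr(G'P)\bigr)^2\leq\tr P\cdot\tr(G'^2P)\leq12\sqrt\eta\;n^7 .$$
On the other hand,
$$\tr(G'P)=\tr(F'Q)=\tr P^{5/2}+\tr(F'E),\qquad|\tr(F'E)|\leq3\eta n^{7/2}.$$
It follows that $\tr P^{5/2}\leq7\eta^{1/4}n^{7/2}$.

Finally, $P$ has rank at most $N$, so
$$\tr P^{5/2}\geq N^{-3/2}(\tr P)^{5/2}\geq2^{-5/2}N^{-3/2}n^5 .$$
Thus $(N/n)^{3/2}\geq\eta^{-1/4}/(7\cdot2^{5/2})$. Since $7\cdot2^{5/2}<12^{3/2}$, the theorem follows. \proofend

\section{Eight and sixteen squares}

It is instructive to evaluate both sides of (\ref{upper}) in the classical case $r=s=N=n$. Here $P$ has trace $n^2$, rank at most $n$ and eigenvalues at most $n$. So $P$ is $n$ times an orthogonal projection of rank $n$, and $\lambda=n$. It follows that
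$$F=-\frac{n-2}{\sqrt n}\,P,\qquad G=-\frac{n-2}{\sqrt n}\,Q .$$
The matrix $Q$ has the eigenvalue $2-n$ with multiplicity $n$, and the eigenvalue $2$ with multiplicity $n^2-n$. Hence (\ref{upper}) implies
$$(n-2)^2\bigl((n-2)^3-8(n-1)\bigr)\leq\sqrt{3n}\;n^4 .$$
For $n=8$ the two sides are $5760$ and approximately $20066$, in agreement with the existence of the Cayley numbers. For $n=16$ they are $514304$ and approximately $454047$. So this one inequality already shows that there is no sixteen square identity.

Two questions are not settled here. The first is the exact order of $\sigma(n)$: we have no reason to think that the exponent $6/5$ is optimal. The second is the case of complex coefficients, where a lower bound $n^{1+c}$ with $c>0$ would imply an exponential lower bound for noncommutative circuits computing the permanent \cite{HWY1}. Our proof relies on the positivity of the Gram matrix and does not extend to that case.

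\begin{thebibliography}{HWY2}

\bibitem[CLR]{CLR} M. D. Choi, T. Y. Lam, B. Reznick, {\it Sums of squares of real polynomials}, Proc. Sympos. Pure Math. 58, Part 2 (1995), 103--126.

\bibitem[Da]{Da} D. M. Davis, {\it A strong nonimmersion theorem for real projective spaces}, Ann. of Math. 120 (1984), 517--528.

\bibitem[F]{F} M. Farber, {\it Topological complexity of motion planning}, Discrete Comput. Geom. 29 (2003), 211--221.

\bibitem[FTY]{FTY} M. Farber, S. Tabachnikov, S. Yuzvinsky, {\it Topological robotics: motion planning in projective spaces}, Int. Math. Res. Not. 2003, no. 34, 1853--1870.

\bibitem[HW]{HW} P. Hayden, A. Winter, {\it Counterexamples to the maximal $p$-norm multiplicativity conjecture for all $p>1$}, Comm. Math. Phys. 284 (2008), 263--280.

\bibitem[Ho]{Ho} H. Hopf, {\it Ein topologischer Beitrag zur reellen Algebra}, Comment. Math. Helv. 13 (1941), 219--239.

\bibitem[Hr]{Hr} P. Hrube\v s, {\it A subquadratic upper bound on Hurwitz's problem and related non-commutative polynomials}, preprint; an earlier version appeared in the Proceedings of the 39th Computational Complexity Conference (2024).

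\bibitem[HWY1]{HWY1} P. Hrube\v s, A. Wigderson, A. Yehudayoff, {\it Non-commutative circuits and the sum-of-squares problem}, J. Amer. Math. Soc. 24 (2011), 871--898.

\bibitem[HWY2]{HWY2} P. Hrube\v s, A. Wigderson, A. Yehudayoff, {\it An asymptotic bound on the composition number of integer sums of squares formulas}, Canad. Math. Bull. 56 (2013), 70--79.

\bibitem[Hu1]{Hu1} A. Hurwitz, {\it \"Uber die Composition der quadratischen Formen von beliebig vielen Variabeln}, Nachr. Ges. Wiss. G\"ottingen (1898), 309--316.

\bibitem[Hu2]{Hu2} A. Hurwitz, {\it \"Uber die Komposition der quadratischen Formen}, Math. Ann. 88 (1923), 1--25.

\bibitem[Ja]{Ja} I. M. James, {\it On the immersion problem for real projective spaces}, Bull. Amer. Math. Soc. 69 (1963), 231--238.

\bibitem[La]{La} K. Y. Lam, {\it Some new results on composition of quadratic forms}, Invent. Math. 79 (1985), 467--474.

\bibitem[Mi]{Mi} R. J. Milgram, {\it Immersing projective spaces}, Ann. of Math. 85 (1967), 473--482.

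\bibitem[Pe]{Pe} A. Peres, {\it Separability criterion for density matrices}, Phys. Rev. Lett. 77 (1996), 1413--1415.

\bibitem[Ra]{Ra} J. Radon, {\it Lineare Scharen orthogonaler Matrizen}, Abh. Math. Sem. Univ. Hamburg 1 (1922), 1--14.

\bibitem[Sh]{Sh} D. B. Shapiro, {\it Compositions of Quadratic Forms}, de Gruyter, Berlin, 2000.

\bibitem[St]{St} E. Stiefel, {\it \"Uber Richtungsfelder in den projektiven R\"aumen und einen Satz aus der reellen Algebra}, Comment. Math. Helv. 13 (1941), 201--218.

\bibitem[Yu]{Yu} S. Yuzvinsky, {\it Orthogonal pairings of Euclidean spaces}, Michigan Math. J. 28 (1981), 131--145.

\end{thebibliography}

\end{document}
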